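# Trivializing the circle in the field theory of a Calabi–Yau category

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a conjecture of Kontsevich. A smooth and proper Calabi–Yau category, presented by a cyclic $A_\infty$-algebra and equipped with a splitting of its noncommutative Hodge filtration, determines a cohomological field theory in all genera. Its correlators are the categorical enumerative invariants of Costello, Căldăraru and Tu. A change of splitting acts through Givental's group, and a splitting compatible with the Calabi–Yau trace gives a flat unit.

## 1. Introduction

Moduli spaces of curves parameterize operations in two ways, according to whether the curves may acquire nodes. Kontsevich conjectured that for a Calabi–Yau category one can pass from the first way to the second; see [KS, §11] and [Des, §1.1]. This would attach Gromov–Witten classes of every genus to a category.

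Smooth curves give a *topological conformal field theory*. Chains on the moduli of surfaces with parameterized boundary act on a complex, and composition is sewing. The Hochschild chains of a proper Calabi–Yau category carry such an action [KS, C1, WW], provided that every surface has an incoming boundary. Rotation of a boundary circle acts as Connes' operator.

Stable curves give a *cohomological field theory*, or CohFT [KM]. This is a family of classes $\Omega_{g,n}(x_1,\dots,x_n)\in H^*(\overline{\mathcal M}_{g,n})$ which factor along the boundary. Tautological relations and the Givental–Teleman theory apply to objects of this second kind.

The bridge should be a trivialization of the circle action, as Drummond-Cole proved in genus zero [DC]. What a category supplies is only the homological trace of a trivialization, namely a splitting of its Hodge filtration. Costello [C2] and Căldăraru–Costello–Tu [CCT, CT] used a splitting to define numbers $\langle\tau_{k_1}(x_1)\cdots\tau_{k_n}(x_n)\rangle_g^{A,s}$, the *categorical enumerative invariants*, by a route that avoids the compactification. We construct the CohFT behind these numbers. The terms in the main theorem are defined in Section 3.

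**Theorem 1.1.** *Let $A$ be a smooth, finite-dimensional, unital, $\mathbb Z/2$-graded cyclic $A_\infty$-algebra over a field of characteristic zero. Let $H$ be its shifted Hochschild homology with the Mukai pairing, and let $s$ be a splitting. There is a CohFT $\Omega^s$ on $H$, defined whenever $2g-2+n>0$, with the following properties, where $n\geq1$ in (1)–(3).*

1. *The splitting is realized by a chain-level trivialization of the circle action. After any such trivialization, the field theory on Hochschild chains factors, uniquely up to homotopy, through an action of the dg modular operad $C_*\overline{\mathcal M}$. On homology this action is $\Omega^s$, whichever trivialization was chosen.*
2. *The correlators are the categorical enumerative invariants:*
$$\langle\tau_{k_1}(x_1)\cdots\tau_{k_n}(x_n)\rangle_g^{A,s}=\int_{\overline{\mathcal M}_{g,n}}\Omega^s_{g,n}(x_1,\dots,x_n)\,\psi_1^{k_1}\cdots\psi_n^{k_n}.$$
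3. *If $s'$ is another splitting and $s=s'R$, then $\Omega^{s'}$ is the Givental transform $R\,\Omega^s$.*
4. *The algebra $H$ has a unit $\mathbf 1$, and $\Omega^s$ has a vacuum. If $s$ is unital, then the unit is flat: $\Omega^s_{g,n+1}(x_1,\dots,x_n,\mathbf 1)=\pi^*\Omega^s_{g,n}(x_1,\dots,x_n)$.*

This has the following consequences for the invariants and for the B-model.

**Corollary 1.2.** *(a) Categorical enumerative invariants satisfy every equation that comes from a relation among $\psi$-decorated boundary strata. In particular they satisfy the WDVV equations, the topological recursion relations and Getzler's relation.*

*(b) Let $X$ be a smooth complex projective variety with a holomorphic volume form, and let $A$ be a $\mathbb Z$-graded cyclic model of its derived category. Every graded splitting gives a CohFT with flat unit on $\bigoplus H^q(X,\Omega^p_X)$, whose correlators are the B-model categorical invariants of $X$.*

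Several parts of this picture were known. In genus zero, the link between trivializations and Givental's action is due to Khoroshkin–Markarian–Shadrin [KMS] and Dotsenko–Shadrin–Vallette [DSV]. Oancea and Vaintrob [OV] extended Drummond-Cole's theorem to all genera with one output.

The closest works are those of Deshmukh and Tu. Deshmukh [Des] presents the Deligne–Mumford properad by homotopy pushouts, which reduces the extension of a field theory to coherent chain-level data on disks and annuli. Tu [Tu] recovers the homology of the Deligne–Mumford modular operad from the framed one, and proves (2) when $A$ is the ground field. Our Proposition 2.2 is a variant of their results. For the numerical invariants, compatibility with Givental's action is proved in [CT], and the string and dilaton equations in [ST].

What is new here is that the homological data alone determine a CohFT, that its integrals are the categorical invariants for every $A$, and that (3) and (4) hold for classes.

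## 2. Executive summary

Here we list the steps of the proof, say where each is carried out, and indicate what is left open. The argument applies to any nondegenerate field theory $L$; write $H$ for its homology.

The first difficulty is that $L$ has a pairing but no chain-level copairing. Its operations therefore form a properad, with inputs and outputs, rather than a modular operad. Section 4 shows that this makes no difference up to homotopy.

**Theorem 2.1.** *The functor $\mathcal O\mapsto\mathcal O^{\to}$ is an equivalence from the homotopy category of framed modular operads to that of self-dual paired properads.*

A nondegenerate field theory thus comes from a unique homotopy class $\rho:C_*\mathcal N\to\mathrm{Ten}_L$, where $\mathcal N$ is the modular operad of framed curves. Let $q:C_*\mathcal N\to C_*\overline{\mathcal M}$ forget the framings. The next two statements are proved in Sections 5 and 6.

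**Proposition 2.2.** *For an unframed modular operad $\mathcal O$, composition with $q$ is a bijection $[C_*\overline{\mathcal M},\mathcal O]\to[C_*\mathcal N,\mathcal O]$. For an unframed paired properad $\mathcal Q$, it is a bijection $[C_*\overline{\mathcal M}^{\to},\mathcal Q]\to[C_*\mathcal N^{\to},\mathcal Q]$. In both cases the homotopy classes on the left are taken among unframed objects.*

**Proposition 2.3.** *Every splitting has a realization.*

A realization gives an isomorphism $\theta:\mathrm{Ten}_L\to\mathrm{Ten}_H$ in the homotopy category, and $\mathrm{Ten}_H$ is unframed. So there is a unique
$$\bar\rho:C_*\overline{\mathcal M}\to\mathrm{Ten}_H\qquad\text{with}\qquad\bar\rho\, q=\theta\rho. \tag{2.1}$$
On homology, $\bar\rho$ is a CohFT $\Omega$ defined for $n\ge1$.

To identify $\Omega$, we repeat Costello's construction of numbers with coefficients in $C_*\overline{\mathcal M}$. The outcome is the Poincaré dual of $\Omega$. In Section 7 this gives the following.

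**Theorem 2.4.** *The CohFT $\Omega$ depends only on the field theory and the splitting. It satisfies part (3) of Theorem 1.1 and, for the field theory of $A$, part (2).*

Disks are left out of all these operads. The unit is recovered in Section 8 from a general statement about CohFTs. Teleman [Te] introduced vacua and obtained them for semisimple theories; semisimplicity turns out to be unnecessary.

**Theorem 2.5.** *A CohFT defined for $n\geq1$ whose algebra has a unit has a unique vacuum. It extends uniquely to $n=0$ as a CohFT with that vacuum.*

Three appendices contain the homotopical background, the conventions on graphs, and a rectification lemma.

We fix once and for all an identification of ribbon graphs with chains on moduli spaces (Lemma 3.8), and we work with a given cyclic model $A$. Morita invariance is known for the numbers [AT], but we do not prove it for the classes. The unit and the case $n=0$ are treated in cohomology only. Finally, we make no comparison with symplectic geometry. Part (1) does show what would suffice: a chain-level Gromov–Witten theory whose restriction along $q$ is equivalent to the field theory of the Fukaya category.

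## 3. Variations on the moduli of curves

All the objects used later are defined in this section. The ground field $\Bbbk$ has characteristic zero. Complexes are $\mathbb Z/2$-graded unless we say otherwise, and Koszul signs are understood. We write $C_*$ for normalized singular chains, with the shuffle product.

A *type* is a pair $(g,S)$ with $S$ a nonempty finite set and $2g-2+|S|>0$. Its *dimension* is $3g-3+|S|$. The notation for graphs is in Appendix B. Let $\Lambda^S$ be the exterior algebra on odd cycles $B_i$, $i\in S$.

**Definition 3.1.** A *framed modular operad* is a dg modular operad [GK] with components $\mathcal O(g,S)$ indexed by types, each of which is a dg $\Lambda^S$-module, naturally in $S$. Gluing along a graph $\Gamma$ must come from a $\Lambda^S$-linear map
$$\mathcal O[\Gamma]:=\Lambda^{E\sqcup S}\otimes_{\Lambda^{\mathrm{Fl}}}\bigotimes_v\mathcal O(g_v,S_v)\longrightarrow\mathcal O(g,S).$$
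Here $\Lambda^{\mathrm{Fl}}\to\Lambda^{E\sqcup S}$ identifies the generators at the two halves of each edge. We call $\mathcal O$ *unframed* if every $B_i$ acts by zero.

**Definition 3.2.** Let $\overline{\mathcal M}_{g,S}$ be the coarse moduli space of stable curves; its fundamental class is always the orbifold one. Let $\mathcal N_{g,S}$ be the space of stable curves with a tangent ray at each marked point and, at each node, a ray in the tensor product of the two tangent lines [KSV]. Gluing takes the tensor product of rays.

Let $B_i$ be the product with the $1$-simplex that turns the $i$th ray once counterclockwise. Then $C_*\mathcal N$ is a framed modular operad, $C_*\overline{\mathcal M}$ is an unframed one, and forgetting rays gives the morphism $q$.

**Definition 3.3.** A *paired complex* is a complex $(L,b)$ with an odd operator $B$ and an even symmetric chain map $m:L\otimes L\to\Bbbk$ such that
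$$B^2=bB+Bb=0,\qquad m(B\otimes1)=m(1\otimes B).$$
It is *nondegenerate* if its homology $H$ is finite-dimensional and the induced form $\eta$ is nondegenerate. We regard $(H,\eta)$ as a paired complex with $b=B=0$.

The framed modular operad $\mathrm{Ten}_L$ has components $L^{\otimes S}$, and its gluing maps contract with $m$. It is functorial for chain maps that preserve $B$ and $m$.

**Definition 3.4.** Let $U$ be the properad generated by $B$ and $m$ with the relations above. It has basis $1$, $B$, $m$, $m(B\otimes1)$.

A *paired properad* is a genus-graded dg properad consisting of $U$ and of components $\mathcal Q(g;I,S)$. Here $(g,S)$ is a type, the nonempty subset $I\subset S$ is the set of inputs, and $S\setminus I$ is the set of outputs. Morphisms are the identity on $U$. We call $\mathcal Q$ *unframed* if $B$ acts by zero on every $\mathcal Q(g;I,S)$.

Composing with $m$ turns an output into an input. This gives maps $\iota:\mathcal Q(g;I,S)\to\mathcal Q(g;I',S)$ for $I\subset I'$. We call $\mathcal Q$ *self-dual* if they are all quasi-isomorphisms.

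**Definition 3.5.** A framed modular operad $\mathcal O$ gives a paired properad with $\mathcal O^{\to}(g;I,S)=\mathcal O(g,S)$, in which composition is gluing and $\iota$ is the identity. A paired complex gives a paired properad with
$$\mathrm{End}_L(g;I,S)=\mathrm{Hom}(L^{\otimes I},L^{\otimes S\setminus I}).$$
The pairing defines a morphism $\mathrm{Ten}_L^{\to}\to\mathrm{End}_L$. It is a quasi-isomorphism when $L$ is nondegenerate.

**Definition 3.6.** A *model* is a nonnegatively $\mathbb Z$-graded paired properad $\mathcal P$ with a quasi-isomorphism to $C_*\mathcal N^{\to}$. It inherits the augmentation $\mathrm{aug}$ of singular chains. A *field theory* is a morphism $\mathcal P\to\mathrm{End}_L$.

A *trace* is an even chain map $\epsilon:L\to\Bbbk$ with $\epsilon B=0$ and with two further properties. On homology it is a counit for the pair-of-pants coproduct. Moreover $\epsilon^{\otimes l}\circ c=\mathrm{aug}(c)\,\epsilon$ for every $c\in\mathcal P$ of genus zero with one input and $l$ outputs.

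We use the following known result as our input.

**Fact 3.7** ([KS, C1, WW, ES], in the form used in [CCT, CT]).

1. *Black-and-white ribbon graphs span a nonnegatively graded paired properad $\mathrm{Rib}$. As a genus-graded dg properad, it is joined by quasi-isomorphisms to the chains on moduli of surfaces with parameterized boundary, and hence [KSV, C2] to $C_*\mathcal N^{\to}$. These preserve the classes of points and, up to sign, the class of $B$.*
2. *Let $A$ be a finite-dimensional unital cyclic $A_\infty$-algebra of parity $d$. Then $\mathrm{Rib}$ acts on the reduced Hochschild complex $L=C_*(A)[d]$, with $B$ acting as Connes' operator and $m$ as the Mukai pairing. If $A$ is smooth, then $L$ is nondegenerate [Sh].*

The disk with one input acts by $\epsilon(a_0)=(a_0,1)$ on Hochschild chains of length zero, and by zero on longer chains. Its graph complex is one-dimensional, in degree zero, so $\epsilon$ is a trace.

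The next lemma is proved in Appendix C. It makes $L$ a field theory in our sense.

**Lemma 3.8.** *There is a model $\mathcal P$ with a quasi-isomorphism of paired properads $\mathcal P\to\mathrm{Rib}$ preserving the classes of points.*

**Definition 3.9.** Give $L((u))$ the differential $b+uB$ and the pairing
$$\langle xu^i,yu^j\rangle=(-1)^jm(x,y)u^{i+j}.$$
Write $[\ ]_-$ and $[\ ]_+$ for the projections to $L_-=L[u^{-1}]$ and to $uL[[u]]$. We regard $L_-$ as a quotient complex, with differential $D$.

A *splitting* is an even map $s:H\to H_*(L[[u]])$ which is the identity modulo $u$ and satisfies $\langle sx,sy\rangle=\eta(x,y)$. It extends to isomorphisms from $H[[u]]$, $H((u))$ and $H_-$ to the homology of $L[[u]]$, $L((u))$ and $L_-$. It is *unital* for a trace $\epsilon$ if $\epsilon(sx)=\epsilon(x)$ for all $x\in H$.

A *realization* of $s$ is a zigzag of quasi-isomorphisms of paired complexes from $L$ to $H$ which carries $sx$ to $x$. This is the meaning of a chain-level trivialization in Theorem 1.1.

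**Definition 3.10.** A *CohFT* on $(H,\eta)$ is a family of even elements $\Omega_{g,S}\in H^*(\overline{\mathcal M}_{g,S})\otimes H^{\otimes S}$, natural in $S$. Its pullback by each gluing map $\xi_\Gamma$ must be the contraction of $\bigotimes_v\Omega_{g_v,S_v}$ by $\eta$. Using $\eta$, we also view $\Omega_{g,n}$ as a multilinear function on $H$. The product on $H$ is given by $\eta(xy,z)=\Omega_{0,3}(x,y,z)$.

If this product has a unit $\mathbf 1$, a *vacuum* is an even series $\mathbf v(z)\in\mathbf 1+zH[[z]]$ with
$$\Omega_{g,n+1}(x_1,\dots,x_n,\mathbf v(\psi_{n+1}))=\pi^*\Omega_{g,n}(x_1,\dots,x_n), \tag{3.1}$$
where $\pi$ forgets the last point. The unit is *flat* if $\mathbf v=\mathbf 1$.

Let $R(z)\in1+z\,\mathrm{End}(H)[[z]]$ be even, with $\eta(R(z)x,R(-z)y)=\eta(x,y)$. The *Givental transform* $R\,\Omega$ [Gi, Te] is a sum over graphs $\Gamma$. Start from $\bigotimes_v\Omega_{g_v,S_v}$, apply $R(-\psi)$ to the tensor factor at each leg, and contract each edge by
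$$a\otimes a'\longmapsto\frac{\eta(a,a')-\eta(R(-\psi)a,R(-\psi')a')}{\psi+\psi'}. \tag{3.2}$$
Then apply $\xi_{\Gamma*}/|\mathrm{Aut}\,\Gamma|$. In terms of arguments, this is the usual formula with $R(\psi)^{-1}$ on the legs and no translation.

## 4. Characterizing the modular operads

In this section we prove Theorem 2.1. Letting the set of inputs vary is an operadic counterpart of the Koszul resolution of [CCT].

The functor $(-)^{\to}$ preserves surjections and quasi-isomorphisms, so it is a right Quillen functor. Call its left adjoint $\mathrm{Env}$.

**Definition 4.1.** Let $\Gamma$ be a graph of type $(g,S)$ and let $\emptyset\ne I\subset S$. Regard each half-edge as an arrow from its vertex to the vertex at the other end of its edge. A set $J$ of flags is *admissible* if

1. each $J_v=J\cap S_v$ is nonempty,
2. every leg in $J$ lies in $I$, and
3. the arrows in $J$ form no cycle.

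Cycles of length one and two are included in (3). Let $\mathcal A(\Gamma,I)$ be the poset of admissible sets.

**Lemma 4.2.** *The nerve of $\mathcal A(\Gamma,I)$ is contractible.*

*Proof.* Since $\Gamma$ is connected, we can order its vertices $v_1,\dots,v_r$ and choose a flag $f_i$ at $v_i$ so that $f_1\in I$ and, for $i>1$, $f_i$ is an arrow to an earlier vertex. Let $\mathcal A_i$ consist of the admissible sets with $J_{v_j}=\{f_j\}$ for all $j\le i$. Then $\mathcal A_0$ is the whole poset and $\mathcal A_r$ is a point.

If $J\in\mathcal A_{i-1}$, its arrows from $v_1,\dots,v_{i-1}$ lead only to earlier vertices. Adding $f_i$ therefore creates no cycle. The natural inclusions
$$J\subset J\cup\{f_i\}\supset(J\setminus S_{v_i})\cup\{f_i\}$$
give a deformation retraction of $\mathcal A_{i-1}$ onto $\mathcal A_i$. ∎

The free framed modular operad and the free paired properad on generators $W$ have components
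$$\bigoplus_\Gamma\Big(\Lambda^{E\sqcup S}\otimes\bigotimes_vW(g_v,S_v)\Big)_{\mathrm{Aut}\,\Gamma},\qquad
\bigoplus_\Gamma\Big(\bigoplus_{J\in\mathcal A(\Gamma,I)}\Lambda^{E\sqcup S}\otimes\bigotimes_vW(g_v;J_v,S_v)\Big)_{\mathrm{Aut}\,\Gamma}. \tag{4.1}$$
In the second formula, $J$ records the inputs of the generators. An edge with one half in $J$ is a composition through $1$ or $B$. An edge with neither half in $J$ is a pair of outputs closed up by $m$ or $m(B\otimes1)$. A leg in $I\setminus J$ is an output turned into an input.

Let $X$ be a cellular object of either kind (Appendix A). The span $F^pX$ of the graphs with at least $p$ edges is a subcomplex, and this filtration is finite in each type. Put $X^\circ=X/F^1X$. Its components are semi-free $\Lambda^S$-modules. For a cellular framed modular operad $\mathcal F$ and a cellular paired properad $\mathcal Q$ we have
$$\mathrm{gr}\,\mathcal F(g,S)=\bigoplus_\Gamma\mathcal F^\circ[\Gamma]_{\mathrm{Aut}\,\Gamma},\qquad
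\mathrm{gr}\,\mathcal Q(g;I,S)=\bigoplus_\Gamma\Big(\operatorname*{colim}_{J\in\mathcal A(\Gamma,I)}\mathcal Q^\circ[\Gamma,J]\Big)_{\mathrm{Aut}\,\Gamma}, \tag{4.2}$$
where $\mathcal Q^\circ[\Gamma,J]=\Lambda^{E\sqcup S}\otimes_{\Lambda^{\mathrm{Fl}}}\bigotimes_v\mathcal Q^\circ(g_v;J_v,S_v)$.

To check the second formula, note that
$$\mathcal Q^\circ(g;I,S)=\bigoplus_{\emptyset\neq K\subset I}\Lambda^S\otimes W(g;K,S).$$
A subset of an admissible set is admissible if it meets every vertex. So, apart from its differential, the diagram $J\mapsto\mathcal Q^\circ[\Gamma,J]$ is a sum of representable diagrams, and its colimit is the sum in (4.1). The weight filtration of Appendix A shows that the diagram is semi-free. Its colimit is therefore also its homotopy colimit.

The operad $\mathrm{Env}\,\mathcal Q$ is cellular on the same generators. Hence $(\mathrm{Env}\,\mathcal Q)^\circ(g,S)=\mathcal Q^\circ(g;S,S)$.

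**Proposition 4.3.** *For a cellular paired properad $\mathcal Q$, the following are equivalent.*

1. *$\mathcal Q$ is self-dual.*
2. *Every map $\iota:\mathcal Q^\circ(g;I,S)\to\mathcal Q^\circ(g;S,S)$ is a quasi-isomorphism.*
3. *The unit $\mathcal Q\to(\mathrm{Env}\,\mathcal Q)^{\to}$ is a quasi-isomorphism.*

*The same holds among unframed objects.*

*Proof.* By induction it suffices to assume (2) in dimensions below $\delta$ and to prove the three conditions equivalent in dimension $\delta$.

Let $\Gamma$ have dimension $\delta$ and at least one edge. Its vertices have smaller dimension. By semi-freeness, every map $\mathcal Q^\circ[\Gamma,J]\to(\mathrm{Env}\,\mathcal Q)^\circ[\Gamma]$ is a quasi-isomorphism. By Lemma 4.2, so is the map from the homotopy colimit. Now (4.2) shows that the unit is a quasi-isomorphism on $F^1$, for every $I$.

On the quotient by $F^1$, the unit is the map in (2). So (2) and (3) are equivalent, and (3) holds when $I=S$. The target of the unit does not depend on $I$, so (3) holds for all $I$ exactly when (1) does.

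In the unframed case, replace every exterior algebra by $\Bbbk$. ∎

*Proof of Theorem 2.1.* The derived unit is an isomorphism on self-dual objects, by Proposition 4.3. If $\mathcal Q\to\mathcal O^{\to}$ is a cellular resolution, then $\mathcal Q$ is self-dual. The factorization $\mathcal Q\to(\mathrm{Env}\,\mathcal Q)^{\to}\to\mathcal O^{\to}$ then shows that the derived counit $\mathrm{Env}\,\mathcal Q\to\mathcal O$ is a quasi-isomorphism. ∎

## 5. Passing to stable curves

We now prove Proposition 2.2. The reason it holds is that $\mathcal N$ and $\overline{\mathcal M}$ are built from the same cells. In either space, let $\partial_p$ be the locus of curves with at least $p$ nodes.

**Lemma 5.1.** *The following maps are quasi-isomorphisms. The sums run over graphs with $p$ edges.*
$$\bigoplus_\Gamma\Big(\Lambda^{E\sqcup S}\otimes^{\mathbb L}_{\Lambda^{\mathrm{Fl}}}\bigotimes_vC_*(\mathcal N_{g_v,S_v},\partial_1)\Big)_{\mathrm{Aut}\,\Gamma}\to C_*(\partial_p\mathcal N_{g,S},\partial_{p+1}), \tag{5.1}$$
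$$\bigoplus_\Gamma\Big(\bigotimes_vC_*(\overline{\mathcal M}_{g_v,S_v},\partial_1)\Big)_{\mathrm{Aut}\,\Gamma}\to C_*(\partial_p\overline{\mathcal M}_{g,S},\partial_{p+1}), \tag{5.2}$$
$$\Bbbk\otimes^{\mathbb L}_{\Lambda^S}C_*(\mathcal N_{g,S},\partial_1)\to C_*(\overline{\mathcal M}_{g,S},\partial_1). \tag{5.3}$$

*Proof.* Let $T\to T'$ be a surjection of tori whose kernel $K$ is connected and acts with finite stabilizers on a compact $T$-pair $X$. The complex $C_*T'\otimes^{\mathbb L}_{C_*T}C_*X$ computes the homology of the homotopy quotient by $K$. In characteristic zero this is the homology of $X/K$. Likewise, coinvariants of a finite group compute the homology of the quotient. We may use exterior algebras in place of chains on tori, because $\Lambda^S\to C_*((S^1)^S)$ is a quasi-isomorphism of algebras compatible with multiplying circles together.

For (5.1), take $K$ to be the kernel of $(S^1)^{\mathrm{Fl}}\to(S^1)^{E\sqcup S}$. Its stabilizers are finite because stable curves have finite automorphism groups. Gluing maps
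$$\coprod_\Gamma\Big(\prod_v\mathcal N_{g_v,S_v}\Big)\Big/\big(K\rtimes\mathrm{Aut}\,\Gamma\big)$$
to $\partial_p\mathcal N_{g,S}$. It identifies the locus where every vertex curve is smooth with $\partial_p\setminus\partial_{p+1}$. So it is a relative homeomorphism of compact triangulable pairs, and (5.1) follows.

The argument for (5.2) is the same, without $K$. For (5.3), the map $\mathcal N_{g,S}/(S^1)^S\to\overline{\mathcal M}_{g,S}$ is a homeomorphism away from $\partial_1$. ∎

*Proof of Proposition 2.2.* The inclusion of unframed objects is a right Quillen functor. Its left adjoint $X\mapsto X/B$ takes a cellular object to a cellular unframed object on the same generators. It suffices to show that it takes cellular resolutions of $C_*\mathcal N$ and $C_*\mathcal N^{\to}$ to resolutions of $C_*\overline{\mathcal M}$ and $C_*\overline{\mathcal M}^{\to}$.

Let $f:\mathcal F\to C_*\mathcal N$ be any morphism with $\mathcal F$ cellular. It sends $F^p$ into $C_*(\partial_p)$, and so induces $f^\circ:\mathcal F^\circ\to C_*(\mathcal N,\partial_1)$. Suppose that $f^\circ$ is a quasi-isomorphism in dimensions below $\delta$. By (4.2) and (5.1), $\mathrm{gr}^pf$ is a quasi-isomorphism in dimension $\delta$ for all $p\geq1$. By induction, $f$ is a quasi-isomorphism if and only if $f^\circ$ is. By (5.2), the same criterion holds for a morphism from a cellular unframed operad to $C_*\overline{\mathcal M}$.

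Now let $f$ be a resolution. Then $f^\circ$ is a semi-free resolution. By (5.3), the map
$$(\mathcal F/B)^\circ=\Bbbk\otimes_{\Lambda^S}\mathcal F^\circ\to C_*(\overline{\mathcal M},\partial_1)$$
is a quasi-isomorphism. Hence so is $\mathcal F/B\to C_*\overline{\mathcal M}$.

Finally let $\mathcal Q\to C_*\mathcal N^{\to}$ be a cellular resolution. By Section 4, $\mathcal F=\mathrm{Env}\,\mathcal Q$ resolves $C_*\mathcal N$. Condition (2) of Proposition 4.3 passes from $\mathcal Q$ to $\mathcal Q/B$ by semi-freeness. Thus both maps in $\mathcal Q/B\to(\mathcal F/B)^{\to}\to C_*\overline{\mathcal M}^{\to}$ are quasi-isomorphisms. ∎

## 6. Trivializing the circle with a splitting

We prove Proposition 2.3 in a slightly stronger form, which is needed in Section 8.

**Lemma 6.1.** *Every splitting has a realization in which each arrow is injective or surjective. If the splitting is unital for $\epsilon$, then $\epsilon$ extends to compatible chain maps to $\Bbbk$, vanishing on the image of $B$, on all terms of the zigzag.*

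*Proof.* Write $\Lambda$ for the exterior algebra on $B$. Choose cycles $\sum u^is_i(x)$ representing $sx$, linearly in $x$. Put
$$L'=\bigoplus_{i\geq0}\Lambda\otimes He_i,\qquad b(xe_0)=0,\qquad b(xe_{i+1})=-B(xe_i).$$
Define $\Lambda$-linear maps $f:L'\to L$ and $p:L'\to H$ by $f(xe_i)=s_i(x)$ and $p(xe_i)=\delta_{i0}x$. Both are quasi-isomorphisms. We make $f$ surjective by adding to $L'$ the free $\Lambda$-module on an acyclic complex, on which $p$ is zero. Give $L'$ the pairing $f^*m$.

Both $f^*m$ and $p^*\eta$ are cocycles on the complex $Y=(L'\otimes L')/\mathrm{im}(B\otimes1-1\otimes B)$. Since $L'$ is semi-free, $1\otimes p:Y\to(L'/BL')\otimes H$ is a quasi-isomorphism. The coefficients of the series
$$\Big(\sum u^ixe_i\Big)\otimes\Big(\sum(-u)^jye_j\Big)$$
are cycles in $Y$. They map to the classes $xe_i\otimes y$, so they span the homology of $Y$. On this series the two cocycles take the values $\langle sx,sy\rangle$ and $\eta(x,y)$, which agree. Hence $f^*m-p^*\eta=h\circ b$ for a functional $h$ on $Y$. By averaging we may assume that $h$ is symmetric.

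Let $j:L'\to K$ be the inclusion into the cone of the identity of $L'$. It splits as a map of graded $\Lambda$-modules. So $h$ extends to a symmetric form $\tilde h$ on $K$ which vanishes on the image of $B\otimes1-1\otimes B$. Give $K$ the pairing $\tilde h\circ b$, and give $H\oplus K$ the orthogonal sum of the pairings. Then
$$L\xleftarrow{\ f\ }L'\xrightarrow{(p,j)}H\oplus K\longleftarrow H$$
is a zigzag of quasi-isomorphisms of paired complexes. The cycle $\sum u^ixe_i$ shows that it realizes $s$.

If $s$ is unital, then $\epsilon f-\epsilon p$ vanishes on the classes $xe_i$, and so is a coboundary on $L'/BL'$. Extend it to $K$ as a coboundary in the same way. ∎

## 7. The relation to categorical enumerative invariants

This section proves Theorem 2.4. The master equation and its distinguished solution come from [C2], and the graph sum from [CT]. We use them with coefficients.

**Definition 7.1.** For a framed modular operad $\mathcal O$, put
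$$\mathcal O_-(g,S)=\mathcal O(g,S)[u_i^{-1}:i\in S],\qquad D=d+\sum u_iB_i,$$
where positive powers of the $u_i$ are set to zero. For a graph $\Gamma$ with a single edge $\{a,a'\}$, let $\tau_\Gamma$ take the coefficient of $u_a^0u_{a'}^0$, apply $B_a$, and glue. A *solution* is a family of even elements $\beta_{g,S}\in\mathcal O_-(g,S)$, natural in $S$, with
$$D\beta_{g,S}+\sum_{|E(\Gamma)|=1}\frac1{|\mathrm{Aut}\,\Gamma|}\,\tau_\Gamma\Big(\bigotimes_v\beta_{g_v,S_v}\Big)=0. \tag{7.1}$$
Let $\mathrm{Sol}(\mathcal O)$ be the set of solutions modulo homotopy over $\Bbbk[t,dt]$.

Equation (7.1) is the Maurer–Cartan equation for $\sum\hbar^g\beta_{g,n}/n!$ in the Sen–Zwiebach Lie algebra $\mathfrak g(\mathcal O)$ of [C2, CCT]. That Lie algebra is complete for the filtration by $2g-2+n$. Filtering further by genus and by pole order shows that $\mathfrak g$ takes quasi-isomorphisms to filtered quasi-isomorphisms. So $\mathrm{Sol}$ is a functor on the homotopy category (Appendix A). If $\mathcal O$ is unframed, an element of $\mathrm{Sol}(\mathcal O)$ is just a family of homology classes.

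By [C2] there is a solution $V$ in $C_*\mathcal N$, the *string vertex*, such that $V_{0,3}$ represents a point and $V_{g,n}$ has degree $6g-6+2n$. Here $u_i^{-1}$ has degree $2$. Put
$$\Psi_S=\prod_{i\in S}(1+\psi_i/u_i)^{-1}.$$
The next lemma is essentially in [C2, Tu]. We prove it to fix the signs.

**Lemma 7.2.** *The element $qV\in\mathrm{Sol}(C_*\overline{\mathcal M})$ has components $\Psi_S\cap[\overline{\mathcal M}_{g,S}]$.*

*Proof.* The complex $(C_*\mathcal N)_-(g,S)$ computes the homology of the oriented orbifold with corners $N_{g,S}=\mathcal N_{g,S}/(S^1)^S$, and likewise for pairs. By (7.1), $V_{g,S}$ is a cycle modulo $\partial_1$. It therefore represents a multiple $c_{g,S}[N_{g,S}]$ of the relative fundamental class.

The face of $N_{g,S}$ indexed by a one-edge graph $\Gamma$ is a circle bundle over $\prod N_{g_v,S_v}$, divided by $\mathrm{Aut}\,\Gamma$. The operator $\tau_\Gamma$ is the transfer of this bundle followed by the quotient map. If $re^{i\vartheta}$ is the smoothing parameter, the boundary orientation is $-d\vartheta$ times the orientation of the base. So in the homology of $(\partial_1,\partial_2)$,
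$$\partial[N_{g,S}]=-\sum_\Gamma\frac1{|\mathrm{Aut}\,\Gamma|}\tau_\Gamma\Big(\bigotimes_v[N_{g_v,S_v}]\Big).$$
This class is nonzero in positive dimension. Comparing with (7.1) gives $c_{g,S}=1$ by induction.

Now forget the rays at the nodes only. The terms $\tau_\Gamma$ become degenerate chains. So $V_{g,S}$ becomes an equivariant cycle on the torus bundle of tangent rays over $\overline{\mathcal M}_{g,S}$, and it represents $[\overline{\mathcal M}_{g,S}]$. On equivariant homology, $u_i$ acts by the Euler class $-\psi_i$ of the $i$th tangent line. The coefficient of $\prod u_i^{-k_i}$ in $qV$ is the constant term of $q(\prod u_i^{k_i}V)$. This is $\prod(-\psi_i)^{k_i}\cap[\overline{\mathcal M}_{g,S}]$. ∎

Let $L$ be a paired complex with a splitting $s$. Let $\varpi(x,y)$ be the coefficient of $u$ in $\langle x,y\rangle$. This form is antisymmetric, and both $L_-$ and $uL[[u]]$ are isotropic. For $x,y\in L_-$ with constant terms $x_0,y_0$, put $\tau(x,y)=m(Bx_0,y_0)$.

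**Definition 7.3.** A pair $(r,G)$ is *adapted to $s$* if

1. $r:L_-\to H_-$ is a chain map inducing $s^{-1}$,
2. $G$ is an even symmetric form on $L_-$ with $G\circ D=-\tau$, and
3. $G([\tilde x]_-,y)=-\varpi(\tilde x,y)$ for every cycle $y\in L_-$ and every cycle $\tilde x\in L((u))$ with class in $s(H_-)$.

*Proof that adapted pairs exist.* Write $L=H\oplus C\oplus bC$. Define a $u$-linear isomorphism $\Sigma:(L[[u]],b)\to(L[[u]],b+uB)$ by sending $x\in H$ to a representative of $sx$, $c\in C$ to $c$, and $bc$ to $(b+uB)c$. Let $r$ be $[\Sigma^{-1}\,\cdot\,]_-$ followed by projection to $H_-$.

The map $\sigma=\Sigma[\Sigma^{-1}\,\cdot\,]_-$ is a chain-level section of $L((u))\to L_-$. Since $\varpi$ is a chain map and $(b+uB)y=Dy+uBy_0$ for $y\in L_-$,
$$\varpi(\sigma Dx,y)+(-1)^{|x|}\varpi(\sigma x,Dy)=-(-1)^{|x|}\varpi(\sigma x,uBy_0)=\tau(x,y).$$
So the symmetrization $G$ of $-\varpi(\sigma x,y)$ satisfies (2).

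For cycles $x$ and $y$ we have $0=\varpi(\sigma x,\sigma y)=\varpi(\sigma x,y)+\varpi(x,\sigma y)$, because $s(H_-)$ is isotropic. Symmetrizing therefore changes nothing on cycles, and (3) holds for $\tilde x=\sigma x$. Any other permitted lift of $x$ differs from $\sigma x$ by a boundary in $uL[[u]]$, and such a boundary pairs to zero with $y$. ∎

The pair just constructed gives the leg and edge contributions used in [CT].

Let $\mathcal C$ be an unframed modular operad. The componentwise tensor product $\mathcal C\otimes\mathrm{Ten}_L$ is framed. For a solution $\beta$ in it, define
$$\Phi_s(\beta)_{g,S}=\sum_\Gamma\frac1{|\mathrm{Aut}\,\Gamma|}\big(\mathrm{glue}_\Gamma\otimes r^{\otimes S}\otimes G^{\otimes E}\big)\Big(\bigotimes_v\beta_{g_v,S_v}\Big)\in\mathcal C(g,S)\otimes H_-^{\otimes S}.$$

**Lemma 7.4.** *The element $\Phi_s(\beta)$ is a cycle, and its class depends only on $s$ and the class of $\beta$. If $\theta$ comes from a realization of $s$, then $\Phi_s(\beta)=(1\otimes\theta)\beta$ in $\mathrm{Sol}(\mathcal C\otimes\mathrm{Ten}_H)$.*

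*Proof.* The differential of $\Phi_s(\beta)$ has terms from the edges and terms from the vertices. By condition (2), the edge terms form the sum over graphs with one distinguished edge, at which $G$ is replaced by $\tau$. By (7.1), the vertex terms form minus the same sum. So $\Phi_s(\beta)$ is a cycle.

Two choices of $r$ differ by a coboundary. Two choices of $G$ differ by a symmetric cocycle that vanishes on pairs of cycles, hence by the coboundary of a symmetric form. Any two adapted pairs are therefore joined over $\Bbbk[t,dt]$ by a chain map and a form satisfying (2). The preceding calculation applies over $\Bbbk[t,dt]$, to this pair and to a homotopy of solutions. It produces a cycle, whose two endpoints are homologous.

Adapted pairs pull back along quasi-isomorphisms of paired complexes that respect splittings. So $\Phi$ is constant along the zigzag of a realization. At the end $H$ of the zigzag, the pair $(\mathrm{id},0)$ is adapted and $\Phi$ is the identity. ∎

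*Proof that $\Omega$ is independent of the realization.* The diagonal $\mathcal N\to\overline{\mathcal M}\times\mathcal N$ and the shuffle product give morphisms of framed modular operads
$$C_*\mathcal N\to C_*(\overline{\mathcal M}\times\mathcal N)\xleftarrow{\ \sim\ }C_*\overline{\mathcal M}\otimes C_*\mathcal N.$$
Call the resulting homotopy class $\Delta$, and use the same letter for the diagonal of $C_*\overline{\mathcal M}$. The element
$$\gamma=(1\otimes\rho)\Delta V\in\mathrm{Sol}(C_*\overline{\mathcal M}\otimes\mathrm{Ten}_L)$$
involves no splitting. By Lemma 7.4 and (2.1),
$$\Phi_s(\gamma)=(1\otimes\bar\rho q)\Delta V=(1\otimes\bar\rho)\Delta(qV).$$
Lemma 7.2 now gives the main formula:
$$\Phi_s(\gamma)_{g,S}=(\Omega_{g,S}\,\Psi_S)\cap[\overline{\mathcal M}_{g,S}]. \tag{7.2}$$
The left side does not involve the realization. The constant term of the right side determines $\Omega_{g,S}$, by rational Poincaré duality. ∎

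From now on we write $\Omega^s$.

*Proof that a change of splitting acts by Givental's formula.* Let $s=s'R$. We compute $\Phi_{s'}(\gamma)$ after transport along a realization of $s$. Then $L$ becomes $H$, the class $\gamma$ becomes the right side of (7.2), and $s'$ becomes $R^{-1}$. An adapted pair is
$$r(x)=[Rx]_-,\qquad G(x,y)=-\varpi([Rx]_-,[Ry]_+).$$
We must evaluate it on $x=a/(1+\psi/u)$ and $y=a'/(1+\psi'/u)$. Expanding in $u^{-1}$ gives
$$[Rx]_-=R(-\psi)x,\qquad[Ry]_+=u\,\frac{R(u)-R(-\psi')}{u+\psi'}\,a',\qquad\varpi(x,uz(u))=-\eta(a,z(\psi))$$
for $z\in H[[u]]$. Hence each leg receives $R(-\psi)$, and
$$G(x,y)=\frac{\eta\big(R(-\psi)a,\,(R(\psi)-R(-\psi'))a'\big)}{\psi+\psi'},$$
which is (3.2). Gluing in $C_*\overline{\mathcal M}$ induces $\xi_{\Gamma*}$. The constant term of (7.2) for $s'$ therefore reads $\Omega^{s'}=R\,\Omega^s$. ∎

It remains to recall the definition of the categorical invariants [CCT, CT]. It uses a second complete dg Lie algebra $\widehat{\mathfrak g}(\mathcal Q)$. This is the product of the homotopy coinvariants of the $\mathcal Q(g;I,S)$ under the circles and permutations, shifted and twisted by the sign representation on the inputs. Its differential combines $D$, $\iota$ and the closing of two outputs by $m(B\otimes1)$. Its bracket composes two operations along one or more edges, with $B$ inserted on each.

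The formulas and their verification use only the structure of a paired properad. As before, the classes of Maurer–Cartan elements form a functor $\widehat{\mathrm{Sol}}$ on the homotopy category. Turning one leg into an input gives the Koszul resolution $\mathfrak g(\mathcal O)\to\widehat{\mathfrak g}(\mathcal O^{\to})$, and so a natural bijection $\bar\iota:\mathrm{Sol}(\mathcal O)\to\widehat{\mathrm{Sol}}(\mathcal O^{\to})$.

The invariants are defined in three steps.

1. In the $\mathbb Z$-graded Lie algebra $\widehat{\mathfrak g}(\mathrm{Rib})$ there is a unique class of Maurer–Cartan elements $\widehat V$ whose leading term is $\bar\iota$ of a point. This is the combinatorial string vertex.
2. The class $\beta^A\in\mathrm{Sol}(\mathrm{Ten}_L)$ is the unique one whose image in $\widehat{\mathrm{Sol}}(\mathrm{End}_L)$ equals that of $\widehat V$.
3. The invariant $\langle\tau_{k_1}(x_1)\cdots\tau_{k_n}(x_n)\rangle^{A,s}_g$ is the pairing of $\Phi_s(\beta^A)_{g,n}$ with $\bigotimes x_iu^{k_i}$. Here $au^{-k}$ pairs with $xu^k$ to give $(-1)^k\eta(a,x)$.

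*Proof that the correlators are the categorical invariants.* The quasi-isomorphisms $\mathrm{Rib}\leftarrow\mathcal P\to C_*\mathcal N^{\to}$ are $\mathbb Z$-graded and preserve the classes of points. By the uniqueness in step 1, they identify $\widehat V$ with $\bar\iota V$. Naturality of $\bar\iota$ then gives $\beta^A=\rho V$.

Apply the augmentation of $C_*\overline{\mathcal M}$ to (7.2). It sends $\gamma$ to $\rho V$ and commutes with $\Phi_s$. So
$$\Phi_s(\beta^A)_{g,n}=\int_{\overline{\mathcal M}_{g,n}}\Omega^s_{g,n}\prod_i\sum_{k\ge0}(-\psi_i)^ku_i^{-k}.$$
Step 3 turns this into the formula of Theorem 1.1(2). This completes the proof of Theorem 2.4. ∎

## 8. Restoring the unit

We first prove Theorem 2.5, which uses nothing from the previous sections. Let $\Omega$ be a CohFT defined for $n\ge1$, and let $\mathbf 1$ be a unit for its algebra. We denote the extra marked point by $\bullet$.

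The geometric input is the following lemma. Its use of purity follows Arbarello and Cornalba [AC]. For $K\subset\{1,\dots,n\}$ with $|K|\geq2$, let
$$\Delta_K\cong\overline{\mathcal M}_{0,|K|+1}\times\overline{\mathcal M}_{g,n-|K|+2}$$
be the divisor in $\overline{\mathcal M}_{g,n+1}$ on which a rational tail carries exactly the points of $K$.

**Lemma 8.1.** *Let $g\geq1$, $n>p$ and $\alpha\in H^p(\overline{\mathcal M}_{g,n+1})$. Suppose that the restriction of $\alpha$ to each $\Delta_K$ lies in $H^0\otimes H^p$, and that $\xi_\Gamma^*\alpha=0$ for every other one-edge graph $\Gamma$. Then $\alpha=0$.*

*Proof.* We use Hassett's spaces of weighted stable curves [Ha, §4]. Keep the weight of $\bullet$ equal to $1$. Scale the other weights down, from generic values above $1/2$, until their sum is less than $1$. Call the final space $Y$. This factors the reduction map $\overline{\mathcal M}_{g,n+1}\to Y$ into maps $Y'\to Y''$, one for each wall $\sum_{i\in K}a_i=1$.

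At such a wall, the image of $\Delta_K$ in $Y'$ is a product $\mathbb P^{|K|-2}\times Z$. The map to $Y''$ projects it onto $Z$ and is an isomorphism elsewhere. Hence
$$H^p(Y'')\to H^p(Y')\oplus H^p(Z)\to H^p(\mathbb P^{|K|-2}\times Z)$$
is exact. The map $\Delta_K\to\mathbb P^{|K|-2}\times Z$ is a product of birational maps of compact orbifolds, so it is injective on each Künneth component. If $\alpha$ descends to $Y'$, its restriction to $\mathbb P^{|K|-2}\times Z$ therefore comes from $Z$, and $\alpha$ descends to $Y''$. Thus $\alpha$ is the pullback of a class $\alpha'\in H^p(Y)$.

The reduction map contracts every rational tail that does not contain $\bullet$. So the locus $\partial Y$ of nodal curves lies in the image $X$ of the other boundary divisors. By [De, 8.2.5], a class in $H^p(X)$ that vanishes on a smooth proper cover has weight less than $p$. Since $H^p(Y)$ is pure of weight $p$, strictness gives $\alpha'|_X=0$. Hence $\alpha'$ comes from $H^p_c(Y\setminus\partial Y)$.

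The orbifold $Y\setminus\partial Y$ fibers over $\mathcal M_{g,1}$ with fiber $(C\setminus\bullet)^n$. This fiber has no compactly supported cohomology below degree $n$. Since $p<n$, the group $H^p_c(Y\setminus\partial Y)$ is zero. ∎

*Proof that the vacuum exists and is unique.* For an even series $\mathbf v\in\mathbf 1+zH[[z]]$, let $\Theta_{g,n}(x_1,\dots,x_n)$ be the left side of (3.1) minus the right side. Put $\Theta_{0,2}=0$.

For a one-edge graph $\Gamma$, the class $\xi_\Gamma^*\Theta$ is obtained by placing $\Theta$ at the vertex carrying $\bullet$, placing $\Omega$ at the other vertex if there is one, and contracting. This follows from the gluing axiom when the vertex of $\bullet$ stays stable without $\bullet$. Otherwise it follows because $\psi_\bullet$ restricts to zero and $\mathbf 1$ is a unit.

Suppose that $\mathbf v$ has been chosen so that $\Theta$ vanishes in cohomological degrees below $p$. In the restriction of the degree $p$ part $\Theta^p$, only the degree zero part of $\Omega$ then appears.

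*Genus zero.* By [Ke], there is no odd cohomology in genus zero, and a class below the top degree is zero if it vanishes on all boundary divisors. So we may assume $p=2l$, and by induction on $n$ it suffices to arrange that $\Theta^{2l}_{0,l+2}=0$. This holds for $l=0$. For $l>0$, consider the symmetric even form
$$T(x_1,\dots,x_{l+2})=\int_{\overline{\mathcal M}_{0,l+3}}\Theta_{0,l+2}(x_1,\dots,x_{l+2}).$$
Integrate $\Theta^{2l}_{0,l+3}$ over the two sides of the divisor relation $(12|3\bullet)=(23|1\bullet)$. A divisor contributes only if its component without $\bullet$ has three special points. Thus
$$T(x_1x_2,x_3,\dots)=T(x_1,x_2x_3,\dots).$$
Setting $x_3=\mathbf 1$ and using symmetry repeatedly gives
$$T(x_1,\dots,x_{l+2})=T(x_1\cdots x_{l+2},\mathbf 1,\dots,\mathbf 1)=\eta(x_1\cdots x_{l+2},w)$$
for a unique even $w$. Replace $\mathbf v$ by $\mathbf v-wz^l$. This leaves lower degrees unchanged, and it kills $T$ because $\int\psi_\bullet^l=1$. No other coefficient of $z^l$ would do, which proves uniqueness.

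*Positive genus.* Suppose that $\Theta^p$ vanishes in genus less than $g$. Then $\Theta^p_{g,n}(x_1,\dots,x_n)$ satisfies the boundary conditions of Lemma 8.1, so it vanishes for $n>p$. The restriction of $\Theta^p_{g,n+1}(x_1,\dots,x_n,\mathbf 1)$ to $\Delta_{\{n,n+1\}}$ is $\Theta^p_{g,n}(x_1,\dots,x_n)$. By descending induction, $\Theta^p_{g,n}=0$ for all $n\geq1$.

Induction on $g$ and then on $p$ finishes the proof. ∎

The genus zero step also gives a criterion for flatness:
$$\mathbf v=\mathbf 1\quad\text{if}\quad\int_{\overline{\mathcal M}_{0,n+1}}\Omega_{0,n+1}(x,\mathbf 1,\dots,\mathbf 1)=0\ \text{ for all }x\text{ and all }n\geq3. \tag{8.1}$$

*Proof that $\Omega$ extends to $n=0$.* Let $g\geq2$ and $\alpha=\Omega_{g,1}(\mathbf v(\psi))$. Let $p_i:\overline{\mathcal M}_{g,2}\to\overline{\mathcal M}_{g,1}$ retain the $i$th point, and let $\varsigma$ be the section on which the two points collide. For $j\geq1$ we have $\psi_1^j=p_1^*\psi^j+\varsigma_*\psi^{j-1}$. With $\mathbf v=\sum\mathbf v_jz^j$, equation (3.1) gives
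$$\Omega_{g,2}(\mathbf v(\psi_1),\mathbf v(\psi_2))=p_1^*\alpha+\varsigma_*\sum_{j\geq1}\psi^{j-1}\Omega_{g,1}(\mathbf v_j).$$
The left side and the last term are symmetric in the two points. So $p_1^*\alpha=p_2^*\alpha$.

The map $(p_1,p_2)$ is birational onto the fiber square of the universal curve $\pi:\overline{\mathcal M}_{g,1}\to\overline{\mathcal M}_g$. Hence $p_{1*}p_2^*=\pi^*\pi_*$, and
$$(2g-2)\alpha=p_{1*}(p_1^*\alpha\cdot p_2^*\psi)=p_{1*}p_2^*(\alpha\psi)=\pi^*\pi_*(\alpha\psi).$$
So $\Omega_{g,0}=\pi_*(\alpha\psi)/(2g-2)$ satisfies (3.1). It is the only such class, since $\pi^*$ is injective.

To check the gluing axiom for a graph without legs, add a leg $\bullet$ at one vertex. By (3.1), the desired identity pulls back to the gluing axiom for the new graph, with $\mathbf v(\psi_\bullet)$ inserted. This pullback is injective. Theorem 2.5 is proved. ∎

**Proposition 8.2.** *Let $L$ be a nondegenerate field theory with a trace $\epsilon$ and a splitting $s$. Then the algebra of $\Omega^s$ has a unit. If $s$ is unital, this unit is flat.*

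*Proof.* We may assume $H\neq0$. Write $\epsilon=\eta(\mathbf 1,-)$ on $H$. The pair-of-pants coproduct is $\Omega^s_{0,3}$ with one leg viewed as an input. So the counit property says that $\mathbf 1$ is a unit.

Call a component *rooted* if it has genus zero and one input. A composite is rooted only if all its factors are. So there is an unframed paired properad $\mathcal K$ whose components $\mathcal K(g;I,S)$ are $\Bbbk$ when rooted and zero otherwise. For the same reason we obtain a paired subproperad $\mathrm{End}^\epsilon_L\subset\mathrm{End}_L$ by requiring, for rooted $\phi$ only, that
$$\epsilon^{\otimes l}\phi=\chi(\phi)\,\epsilon\qquad\text{for some }\chi(\phi)\in\Bbbk.$$
The scalars define a morphism $\chi:\mathrm{End}_L^\epsilon\to\mathcal K$. By the definition of a trace, the field theory lands in $\mathrm{End}^\epsilon_L$, and its composite with $\chi$ is the augmentation.

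Let $s$ be unital, and let $f:L_1\to L_2$ be an arrow of the zigzag in Lemma 6.1. Let $\mathrm{End}_f$ consist of the pairs $(\phi_1,\phi_2)$ with $f^{\otimes S\setminus I}\phi_1=\phi_2f^{\otimes I}$. It is the pullback of two quasi-isomorphisms, one of them surjective. So both projections $\mathrm{End}_f\to\mathrm{End}_{L_i}$ are quasi-isomorphisms. There is an evident map $\mathrm{Ten}_{L_1}^{\to}\to\mathrm{End}_f$, so the resulting equivalence agrees with the one that $f$ induces on $\mathrm{Ten}$.

Let $\mathrm{End}_f^\epsilon$ consist of the pairs with $\phi_2\in\mathrm{End}^\epsilon_{L_2}$. For such a pair, $\phi_1\in\mathrm{End}^\epsilon_{L_1}$ with the same scalar. A rooted component of $\mathrm{End}^\epsilon_{L_i}$ is the kernel of the map $\phi\mapsto\epsilon^{\otimes l}\phi$ to $L_i^\vee/\Bbbk\epsilon$. The same holds for $\mathrm{End}^\epsilon_f$, with target $L_2^\vee/\Bbbk\epsilon$. These maps are surjective: if $\epsilon(a)=1$ and $\lambda\in L_2^\vee$, use the pair $(a^{\otimes l}\lambda f,\ f(a)^{\otimes l}\lambda)$, and similarly for each $L_i$. By the five lemma, both maps $\mathrm{End}^\epsilon_f\to\mathrm{End}^\epsilon_{L_i}$ are quasi-isomorphisms.

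We have therefore lifted $(\theta\rho)^{\to}$ to a homotopy class $C_*\mathcal N^{\to}\to\mathrm{End}^\epsilon_H$ whose composite with $\chi$ is the augmentation. By Proposition 2.2, it factors through $C_*\overline{\mathcal M}^{\to}$. By the uniqueness in that proposition, the factorization induces $\bar\rho^{\to}$ in $\mathrm{End}_H$ and the augmentation in $\mathcal K$.

For $n\geq3$, the class $[\overline{\mathcal M}_{0,n+1}]$ has augmentation zero. So it acts by a map $H\to H^{\otimes n}$ that is killed by $\epsilon^{\otimes n}$. This is the hypothesis of (8.1). ∎

*Proof of Theorem 1.1.* By Fact 3.7 and Lemma 3.8, the Hochschild complex is a nondegenerate field theory with a trace. Theorem 2.1 and Propositions 2.2 and 2.3 give the factorization (2.1). Theorem 2.4 completes part (1) and gives parts (2) and (3). Proposition 8.2 and Theorem 2.5 give part (4) and the classes with $n=0$. ∎

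*Proof of Corollary 1.2.* For (a), multiply the relation by $\Omega^s$ and integrate. The gluing axiom and Theorem 1.1(2) express each term through categorical invariants.

For (b), let $d=\dim X$. Before shifting, Hochschild homology lies in degrees at least $-d$, and the trace is supported in degree $-d$. For a graded splitting, the coefficient of $u^i$ in $sx$ has degree $|x|+2i$. The trace kills it when $i>0$, so $s$ is unital. ∎

## Appendix A. Homotopical background

Framed modular operads, paired properads, their unframed versions, and genus-graded properads are all algebras over colored dg operads. In characteristic zero, such algebras form a model category whose weak equivalences are the quasi-isomorphisms and whose fibrations are the surjections [Hi]. The proof applies equally to $\mathbb Z/2$-graded complexes. Every object is fibrant.

An object is *cellular* if it is built from the initial object by successively adjoining free generators whose differentials lie in the part already built. We adjoin one finite-dimensional representation of the relevant permutation group at a time. Cellular objects are cofibrant, and every object has a cellular resolution.

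The differential of a generator involves finitely many earlier generators. So we can give the generators positive integer weights for which the differential strictly lowers total weight. We call the resulting increasing filtration the *weight filtration*.

A dg module is *semi-free* if it has an exhaustive increasing filtration whose quotients are free on cycles. Tensor products with semi-free modules compute derived tensor products. Semi-free diagrams of complexes are defined in the same way, with representable diagrams in place of free modules. Their colimits compute homotopy colimits.

We also use the Goldman–Millson theorem in the form of [DR]. Consider a morphism of dg Lie algebras that are complete for filtrations starting in weight one. If it is a quasi-isomorphism on associated graded objects, then it induces a bijection on homotopy classes of Maurer–Cartan elements.

## Appendix B. Graphs

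A *graph of type $(g,S)$* is a connected stable graph of genus $g$ with legs labeled by $S$. Loops and multiple edges are allowed. We write $E$ for its set of edges and $\mathrm{Fl}$ for its set of *flags*, meaning half-edges and legs. A vertex $v$ has genus $g_v$ and set of flags $S_v$. Automorphisms fix the legs, and sums over graphs run over isomorphism classes.

Since $S$ is nonempty, so is every $S_v$. The dimensions of the types $(g_v,S_v)$ add up to the dimension of $(g,S)$ minus $|E|$. In particular, if the graph has an edge, every vertex has smaller dimension than the graph.

## Appendix C. Proof of Lemma 3.8

We work with $\mathbb Z$-graded genus-graded properads whose operations have at least one input and satisfy $2g-2+|S|\geq0$. The *unstable part* consists of the components with $2g-2+|S|=0$.

Fact 3.7 gives an isomorphism $\mathrm{Rib}\cong C_*\mathcal N^{\to}$ in the homotopy category. Complex conjugation is an automorphism of $\mathcal N$ that reverses the circle. Composing with it if necessary, we may assume that the class of $B$ is preserved.

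The free properad on $B$ and a symmetric $m$ surjects onto $U$, bijectively in degree zero. So $\mathrm{Rib}$ has a nonnegatively graded cellular resolution $\mathcal R$ whose unstable generators are $m$, $B$, and others of degree at least two. Represent the isomorphism above by a morphism $\mathcal R\to C_*\mathcal N^{\to}$.

The properad $U$ lies in degrees $0$ and $1$ and has zero differential. Both morphisms out of $\mathcal R$ therefore fix $m$ and $B$ and kill the other unstable generators. So they restrict to the same quasi-isomorphism $\mathcal R^{\mathrm{un}}\to U$ on the unstable part, and both factor through the paired properad
$$\mathcal P=\mathcal R\sqcup_{\mathcal R^{\mathrm{un}}}U.$$

It remains to see that $\mathcal R\to\mathcal P$ is a quasi-isomorphism. The stable components of $\mathcal P$ are given by (4.1). Those of $\mathcal R$ are given by the same formula, with each edge and leg labeled by a component of $\mathcal R^{\mathrm{un}}$ instead of $U$. Filter both by the total weight of the stable generators. On the associated graded objects only the differential of $\mathcal R^{\mathrm{un}}$ remains, and the Künneth formula applies. The filtration is exhaustive and bounded below, so the result follows. ∎
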